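\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage{amssymb}

\title[Spinor groups and $R$-equivalence]
{Spinor groups and $R$-equivalence\\ in cohomological dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introproposition}[introtheorem]{Proposition}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{subsec}[theorem]{}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
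\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\cd}{cd}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gbar}{\overline{\Gamma}}
\newcommand{\qf}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
Let $k$ be an infinite field of characteristic not $2$ with $I^4k=0$, for instance
one of cohomological $2$-dimension at most $3$. We prove that $R$-equivalence is
trivial on $\Spin(q)(k)$ for every nondegenerate quadratic form $q$ over $k$ of
dimension at least $7$. This establishes the analogue of Suslin's conjecture on
$\SK_1$ in cohomological dimension $3$ for these groups, and in particular for all
simply connected groups of type $B_n$. More precisely, $\Spin(q)(k)$ is generated by
the spinor groups of the five-dimensional subforms of $q$. We deduce weak
approximation for $\Spin(q)$, and the injectivity of the norm map
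$A_0(X,K_1)\to k^\times$ for the quadric $X$ defined by $q$.
\end{abstract}
\maketitle

\section*{Introduction}

We fix an infinite field $k$ of characteristic different from $2$.
Quadratic spaces $(V,q)$ over $k$ are finite-dimensional and nondegenerate.
We denote by $I^nk$ the $n$-th power of the fundamental ideal of the Witt ring
of $k$, and by $\cd_2k$ the cohomological $2$-dimension of $k$.

Let $G$ be a semisimple simply connected $k$-group, and let $G(k)/R$ be the quotient
of $G(k)$ by the subgroup of those points which can be joined to the identity by a
rational curve. When $G=\SL_1(A)$ for a central simple algebra $A$, this quotient is
the reduced Whitehead group $\SK_1(A)$, see \cite{Vos98}. Platonov's examples show
that $\SK_1(A)$ can be nonzero over a field of cohomological dimension $4$, and Suslin
\cite{Sus91} conjectured that it vanishes in cohomological dimension at most $3$.
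Suslin's conjecture is thus the inner type $A$ case of the following problem:
\begin{center}
\emph{Is $G(k)/R$ trivial when $k$ has cohomological dimension at most $3$?}
\end{center}
For the background we refer to \cite{Gil09}. The corresponding problem in dimension
at most $2$ is studied in \cite{CTGP04}, \cite{Gil19} and, for isotropic groups, in
\cite{Ces26}. For adjoint groups the answer in dimension $3$ is negative \cite{Gil97}.

Here we consider the groups $G=\Spin(V)$. Such a group is $k$-rational, and so has
trivial $R$-equivalence, if $\dim V\leq5$ or if $V$ is isotropic \cite{Pla79}.
The same is true if $q$ is the orthogonal sum of a Pfister neighbour and a form of
dimension at most $2$, see \cite{CM01}. If $q$ is an \emph{Albert form}, that is, a
form of dimension $6$ and determinant $-1$, then $G=\SL_1(A)$ for a biquaternion
algebra $A$. In this case Rost embedded $G(k)/R$ into $H^4(k,\Zz/2)$, see \cite{Mer95}
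and \cite[\S17]{KMRT98}, and this solves the problem. Merkurjev \cite{Mer00} went on
to study invariants of degree $4$ for simply connected groups of rank $3$.
For forms of arbitrary dimension, Chernousov and Merkurjev \cite{CM01} expressed
$G(k)/R$ in terms of the $K$-cohomology of the quadric $q=0$, but, as far as we know,
the vanishing of this group in cohomological dimension $3$ has remained open.
Note that a bound on the cohomological dimension gives no bound on the dimension of
anisotropic forms \cite{Mer91}.

We solve the problem for all forms of dimension at least $7$. The only property of
$k$ that we use is the equality $I^4k=0$, which holds whenever $\cd_2k\leq3$.

\begin{introtheorem}[Theorem \ref{thm:main}(ii)]\label{thm:intro-main}
Assume that $I^4k=0$. Let $(V,q)$ be a quadratic space over $k$ such that
$\dim V\geq7$ or $q$ is an Albert form. Then $\Spin(V)(k)$ is generated by the
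subgroups $\Spin(U)(k)$, where $U$ runs over the nondegenerate subspaces of $V$ of
dimension $5$.
\end{introtheorem}

\begin{introcorollary}\label{cor:intro-R}
Under the assumptions of Theorem \ref{thm:intro-main} we have
\[
\Spin(V)(k)/R=1.
\]
\end{introcorollary}
\begin{proof}
By Lemma \ref{lem:cayley}, all the generators given by Theorem \ref{thm:intro-main}
are $R$-equivalent to the identity.
\end{proof}

For Albert forms Corollary \ref{cor:intro-R} is a consequence of Rost's theorem;
the new case is $\dim V\geq7$. The only spinor groups which are neither covered by the
corollary nor of rank at most $2$ come from six-dimensional forms of nontrivial
discriminant. They are of outer type $A_3$, and we can treat them only under a
stronger assumption on $k$ (Proposition \ref{prop:intro-u}). We prove nothing about
the other groups of type $A$, about orthogonal involutions on nonsplit algebras, or
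about exceptional groups.

The proof of Theorem \ref{thm:intro-main} is elementary. We write an element of the
Clifford group as a product of vectors, and we shorten this product modulo the spinor
groups of five-dimensional subspaces. By a theorem of Wonenburger, a long product can
be rewritten so that it contains four consecutive, pairwise orthogonal vectors.
If they span a subspace $W$ of determinant $d$, then $q_W\otimes\qf{1,d}$ is similar
to a $3$-fold Pfister form. Such a form is universal when $I^4k=0$, and this lets us
replace the four vectors by two. The replacement introduces a factor of norm $-1$,
whose class turns out to be independent of all choices.

\subsection*{Groups of types $B$ and $C$}

\begin{introcorollary}[Corollary \ref{cor:BC}]
Assume that $\cd_2k\leq3$. Let $G$ be a semisimple simply connected $k$-group such
that every component of its absolute Dynkin diagram is of type $B_n$ or $C_n$.
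Then $G(k)/R=1$.
\end{introcorollary}

\subsection*{Spinor norms and $K$-cohomology of quadrics}

Let $X$ be the projective quadric $q=0$. Let $A_0(X,K_1)$ be the cokernel of the
residue map
\[
\bigoplus_{y}K_2(k(y))\longrightarrow\bigoplus_{x}k(x)^\times,
\]
where $y$ and $x$ run over the points of $X$ of dimension $1$ and $0$, respectively.
The norms of the extensions $k(x)/k$ define a homomorphism $A_0(X,K_1)\to k^\times$.

\begin{introcorollary}
Under the assumptions of Theorem \ref{thm:intro-main}, the norm homomorphism
$A_0(X,K_1)\to k^\times$ is injective.
\end{introcorollary}
\begin{proof}
The main theorem of \cite{CM01} states that the kernel of this homomorphism is
isomorphic to $\Spin(V)(k)/R$. Now apply Corollary \ref{cor:intro-R}.
\end{proof}

\begin{introcorollary}[Corollary \ref{cor:four}]
Under the assumptions of Theorem \ref{thm:intro-main}, every product of an even
number of nonzero values of $q$ is a product of four values of $q$.
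\end{introcorollary}

\subsection*{Weak approximation}

\begin{introproposition}[Proposition \ref{prop:wa}]
Under the assumptions of Theorem \ref{thm:intro-main}, let $\Sigma$ be a finite set of
pairwise inequivalent valuations of $k$ of rank one. Then $\Spin(V)(k)$ is dense in
$\prod_{\nu\in\Sigma}\Spin(V)(k_\nu)$.
\end{introproposition}

\subsection*{Fields of small $u$-invariant}

\begin{introproposition}[Proposition \ref{prop:u}]\label{prop:intro-u}
Assume that every quadratic form of dimension $10$ over $k$ is isotropic. Then
$\Spin(V)(k)/R=1$ for every quadratic space $V$ of dimension at least $5$.
\end{introproposition}

This applies to $C_3$-fields, such as function fields of complex threefolds, and to
function fields of $p$-adic curves \cite{PS10}, \cite{Lee13}. Over these fields,
therefore, no exception is needed in dimension $6$.


\section{Preliminaries}

We use \cite{Lam05} and \cite{Sch85} as references for quadratic forms and Clifford
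groups, and \cite{KMRT98} for classical algebraic groups. The restriction of $q$ to a
subspace $W\subset V$ is denoted by $q_W$. If $V$ is anisotropic, then all its
subspaces are nondegenerate.

\begin{subsec}\label{subsec:pfister}
\textit{Pfister forms.}
An $n$-fold Pfister form is a product $\qf{1,c_1}\otimes\dots\otimes\qf{1,c_n}$ with
$c_i\in k^\times$. These forms generate $I^nk$, so $I^4k=0$ if and only if all
$4$-fold Pfister forms over $k$ are hyperbolic.

By the Milnor conjectures, proved in \cite{Voe03} and \cite{OVV07}, we have
$I^4k/I^5k\simeq H^4(k,\Zz/2)$. If $\cd_2k\leq3$, then a $4$-fold Pfister form
lies in $I^5k$. Since its dimension is less than $2^5$, it is hyperbolic by the
Arason--Pfister Hauptsatz \cite[Ch.~X]{Lam05}. Thus $\cd_2k\leq3$ implies $I^4k=0$.

We shall need two facts on binary forms. Let $a,d\in k^\times$. First, $\qf{1,-d}$
represents $a$ if and only if $\qf{1,-a}$ represents $d$, since both conditions say
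that $\qf{1,-a,-d}$ is isotropic. Second, when these conditions hold, we have
\begin{equation}\label{eq:round}
d\cdot\qf{1,-a}\simeq\qf{1,-a},
\end{equation}
because the two sides represent $d$ and have the same determinant.
\end{subsec}

\begin{subsec}\label{subsec:clifford}
\textit{Clifford groups.}
Let $(V,q)$ be a nonzero quadratic space, with Clifford algebra $C(V)$. For $m\geq0$
we set
\[
\Gamma_m(V)=\{\lambda v_1\cdots v_m\mid
\lambda\in k^\times,\ v_i\in V,\ q(v_i)\neq0\}\subset C(V)^\times.
\]
Since $v^2=q(v)$, we have
\[
\Gamma_m(V)\subset\Gamma_{m+2}(V),\qquad
\Gamma_m(V)^{-1}=\Gamma_m(V),\qquad
\Gamma_m(V)\,\Gamma_n(V)=\Gamma_{m+n}(V).
\]
The union of these sets is the Clifford group $\Gamma(V)$, and their union over even
$m$ is the even Clifford group $\Gamma^+(V)$. Let $x\mapsto x^*$ be the
antiautomorphism of $C(V)$ which is the identity on $V$. The \emph{norm} $N(x)=xx^*$
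is a homomorphism $\Gamma(V)\to k^\times$, and
\[
N(\lambda v_1\cdots v_m)=\lambda^2q(v_1)\cdots q(v_m).
\]
We have
\[
\Spin(V)(k)=\{x\in\Gamma^+(V)\mid N(x)=1\}.
\]

There is an exact sequence
\begin{equation}\label{eq:clifford}
1\to k^\times\to\Gamma(V)\xrightarrow{\ \rho\ }\Orth(V)(k)\to1,
\end{equation}
where $\rho(x)(v)=(-1)^mxvx^{-1}$ for $x\in\Gamma_m(V)$, see
\cite[Ch.~9, \S3]{Sch85}. The map $\rho$ sends an anisotropic vector $v$ to the
reflection $\tau_v$ in the hyperplane $v^\perp$, and $\Gamma^+(V)$ is the preimage of
$\SO(V)(k)$.

For a nondegenerate subspace $W\subset V$ we regard $C(W)$ as a subalgebra of $C(V)$,
so that $\Gamma(W)\subset\Gamma(V)$ and $\Spin(W)\subset\Spin(V)$. Let $\sigma_W$ be
the isometry of $V$ which equals $-1$ on $W$ and $1$ on $W^\perp$. Every isometry of
square $1$ has this form. If $w_1,\dots,w_r$ is an orthogonal basis of $W$, then
\begin{equation}\label{eq:sigma}
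\rho(w_1\cdots w_r)=\sigma_W.
\end{equation}
\end{subsec}

\begin{subsec}\label{subsec:R}
\textit{$R$-equivalence.}
Let $G$ be a connected linear algebraic $k$-group, and let $\mathcal{O}$ be the
semilocal ring of $\Aa^1_k$ at the points $0$ and $1$. An element $g\in G(k)$ is
called \emph{$R$-trivial} if there is $\gamma\in G(\mathcal{O})$ with $\gamma(0)=1$
and $\gamma(1)=g$. The $R$-trivial elements form a normal subgroup $RG(k)$, and
$G(k)/R=G(k)/RG(k)$, see \cite{CTS77}, \cite{Gil09}. A homomorphism of algebraic
groups sends $R$-trivial elements to $R$-trivial elements. The next lemma is classical.
\end{subsec}

\begin{lemma}\label{lem:cayley}
Let $G=\Sp(A,\sigma)$, where $A$ is a central simple $k$-algebra with a symplectic
involution $\sigma$. Then $G(k)/R=1$. In particular, $\Spin(U)(k)/R=1$ for every
quadratic space $U$ of dimension $5$.
\end{lemma}
\begin{proof}
Let $\Omega\subset G$ be the dense open subset on which $1+g$ is invertible. The
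Cayley transform $g\mapsto s=(g-1)(g+1)^{-1}$ identifies $\Omega$ with an open subset
of the vector space of skew elements of $(A,\sigma)$. For $g\in\Omega(k)$, the curve
$t\mapsto(1+ts)(1-ts)^{-1}$ in $G$ is defined at $0$ and $1$, and it joins $1$ to $g$.
Now let $g\in G(k)$ be arbitrary. Since $k$ is infinite, the nonempty open subset
$\Omega\cap g\Omega^{-1}$ of $\Omega$ has a $k$-point. Hence $g$ is a product of two
elements of $\Omega(k)$, and it is $R$-trivial.

If $\dim U=5$, then $\Spin(U)\simeq\Sp(C_0(U),*)$ by the exceptional isomorphism
$B_2=C_2$, see \cite[\S15.C and \S26]{KMRT98}.
\end{proof}


\section{Products of vectors in the Clifford group}

From now on $(V,q)$ is a quadratic space of dimension at least $5$. We shall compute
with products of vectors modulo certain $R$-trivial elements, in the spirit of
\cite{CM01}. In this section we make no assumption on $I^4k$.

\begin{definition}
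We denote by $S(V)$ the subgroup of $\Spin(V)(k)$ generated by the groups
$\Spin(U)(k)$ for all nondegenerate subspaces $U\subset V$ of dimension $5$.
\end{definition}

Conjugation by $x\in\Gamma(V)$ maps $\Spin(U)(k)$ onto $\Spin(\rho(x)U)(k)$. Therefore
$S(V)$ is normal in $\Gamma(V)$. We set
\[
\Gbar=\Gamma(V)/S(V),
\]
we write $[x]\in\Gbar$ for the class of $x$, and we denote by $\Gbar_m$ the image of
$\Gamma_m(V)$ in $\Gbar$. The norm and the parity of $x$ depend only on $[x]$.

\begin{lemma}\label{lem:small}
\leavevmode
\begin{enumerate}
\item[(i)] Let $U\subset V$ be a nonzero nondegenerate subspace of dimension at
most $5$. If $x,y\in\Gamma(U)$ have the same parity and the same norm, then $[x]=[y]$.
\item[(ii)] The group $\Gbar$ is abelian. If $v,w\in V$ and $q(v)=q(w)\neq0$, then
$[v]=[w]$.
\item[(iii)] Assume that $V$ is anisotropic. If $x,y\in\Gamma_2(V)$ have the same
norm, then $[x]=[y]$.
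\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $xy^{-1}\in\Spin(U)(k)$, and $U$ is contained in a nondegenerate subspace
of $V$ of dimension $5$.

(ii) The span of two anisotropic vectors $v,w$ has a radical of dimension at most $1$,
so it lies in a nondegenerate subspace of dimension at most $3$. By (i) we have
$[vw]=[wv]$, and also $[v]=[w]$ if $q(v)=q(w)$. Since $\Gamma(V)$ is generated by
scalars and anisotropic vectors, $\Gbar$ is abelian.

(iii) Apply (i) to the span of the four vectors which occur in $x$ and $y$.
\end{proof}

\begin{corollary}\label{cor:isotropic}
Assume that $V$ is isotropic. Then there is a nondegenerate subspace $U\subset V$ of
dimension $5$ such that every element of $\Gamma^+(V)$ has the same class as an
element of $\Gamma^+(U)$.
\end{corollary}
\begin{proof}
Choose $U$ containing a hyperbolic plane. Then $q_U$ represents all elements of
$k^\times$. By Lemma \ref{lem:small}(ii), each anisotropic vector of $V$ has the same
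class as a vector of $U$.
\end{proof}

It remains to study anisotropic spaces. The following lemma holds for all quadratic
spaces \cite{Won66}. We include a proof in the anisotropic case, where it is short.

\begin{lemma}[Wonenburger]\label{lem:wonenburger}
Every isometry $g$ of an anisotropic quadratic space $(M,q)$ is a product of two
isometries of square $1$.
\end{lemma}
\begin{proof}
It suffices to find an isometry $\sigma$ with $\sigma^2=1$ and
$\sigma g\sigma=g^{-1}$, for then $g=\sigma\cdot\sigma g$ and $(\sigma g)^2=1$.
We use induction on $\dim M$, the case $M=0$ being trivial.

For $f\in k[T,T^{-1}]$ set $\bar f(T)=f(T^{-1})$. The operator $\bar f(g)$ is adjoint
to $f(g)$ and commutes with it. It follows that
\begin{equation}\label{eq:normal}
q(f(g)v)=q(\bar f(g)v)\quad\text{for all }v\in M.
\end{equation}
Fix $v\neq0$ and set $M_1=k[g,g^{-1}]\,v$. Since $M$ is anisotropic,
\eqref{eq:normal} shows that $f(g)v=0$ implies $\bar f(g)v=0$. Thus the rule
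\[
f(g)v\longmapsto\bar f(g)v
\]
defines a linear map $\sigma_1\colon M_1\to M_1$. It is an isometry by
\eqref{eq:normal}, its square is $1$, and $\sigma_1g\sigma_1=g^{-1}$ on $M_1$.
We have $M=M_1\oplus M_1^\perp$, and $M_1^\perp$ is stable under $g$. We conclude by
applying the induction hypothesis to $M_1^\perp$.
\end{proof}

\begin{corollary}\label{cor:two-blocks}
Assume that $V$ is anisotropic, and let $x\in\Gamma_m(V)$ with $m\geq1$. Then
\[
x=\lambda\,(w_1\cdots w_r)(w'_1\cdots w'_s),\qquad
r+s\leq m,\quad r+s\equiv m\pmod 2,
\]
where $\lambda\in k^\times$, and each of the families $w_1,\dots,w_r$ and
$w'_1,\dots,w'_s$ consists of pairwise orthogonal nonzero vectors.
\end{corollary}
\begin{proof}
We have $x\in\Gamma(M)$ for a subspace $M\subset V$ of dimension at most $m$.
By Lemma \ref{lem:wonenburger}, applied to $M$, there are subspaces $W,W'\subset M$
with $\rho(x)=\sigma_W\sigma_{W'}$. Set $W_0=W\cap W'$, and let $W_1$ and $W'_1$ be
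the orthogonal complements of $W_0$ in $W$ and in $W'$. Then
\[
\rho(x)=(\sigma_{W_1}\sigma_{W_0})(\sigma_{W_0}\sigma_{W'_1})
=\sigma_{W_1}\sigma_{W'_1}.
\]
Moreover, $W_1\cap W'_1\subset W_0\cap W_0^\perp=0$, so that
$\dim W_1+\dim W'_1\leq m$. Let $w_1,\dots,w_r$ and $w'_1,\dots,w'_s$ be orthogonal
bases of $W_1$ and $W'_1$. The formula for $x$ follows from \eqref{eq:clifford} and
\eqref{eq:sigma}, and the congruence follows by comparing parities.
\end{proof}


\section{Four orthogonal vectors}\label{sec:four}

In this section we assume that $I^4k=0$ and that $V$ is anisotropic.
The proof of Theorem \ref{thm:intro-main} uses the assumption on $k$ only through the
following lemma.

\begin{lemma}\label{lem:two-values}
Let $W\subset U\subset V$ be subspaces with $\dim W=4$ and $\dim U=5$. Let
$d\in k^\times$ be a representative of the determinant of $q_W$, and let
$a\in k^\times$ be a value of $\qf{1,-d}$. Then there exists $y\in\Gamma_2(U)$ with
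$N(y)=a$.
\end{lemma}
\begin{proof}
We can write $q_W\simeq\qf{a_1,a_2,a_3,a_1a_2a_3d}$ with $a_i\in k^\times$.
By \eqref{eq:round},
\[
q_W\otimes\qf{1,-a}\simeq\qf{a_1,a_2,a_3,a_1a_2a_3}\otimes\qf{1,-a}\simeq a_1\pi,
\]
where $\pi$ is the $3$-fold Pfister form
\[
\pi=\qf{1,a_1a_2}\otimes\qf{1,a_1a_3}\otimes\qf{1,-a}.
\]
Let $e\in U$ be a nonzero vector orthogonal to $W$. The form $a_1\pi\perp\qf{q(e)}$ is
a subform of dimension $9$ of
\[
a_1\,\pi\otimes\qf{1,a_1q(e)}.
\]
The latter form has dimension $16$, and it is hyperbolic because $I^4k=0$. So it has
a totally isotropic subspace of dimension $8$, which meets every subspace of dimension
$9$ nontrivially. Hence $q_W\perp(-a)q_W\perp\qf{q(e)}$ is isotropic.

This means that there are $u,u'\in W$ and $\mu\in k$, not all zero, such that
\[
q(u+\mu e)=a\,q(u').
\]
Set $v=u+\mu e\in U$. The vectors $v$ and $u'$ are not both zero. Since $V$ is
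anisotropic, the last equation shows that neither of them is zero. The element
$y=v\,(u')^{-1}$ lies in $\Gamma_2(U)$ and has norm $a$.
\end{proof}

\begin{construction}\label{constr:eps}
Let $U\subset V$ be a subspace of dimension $5$. We define a class $\eps_U\in\Gbar$.
Choose pairwise orthogonal nonzero vectors $w_1,w_2,w_3,w_4\in U$, let $W$ be their
span, and set
\[
d=q(w_1)q(w_2)q(w_3)q(w_4)=N(w_1w_2w_3w_4).
\]
The form $\qf{1,-d}$ represents $-d$. By Lemma \ref{lem:two-values} there is
$y\in\Gamma_2(U)$ with $N(y)=-d$. Then $w_1w_2w_3w_4\,y^{-1}$ is an element of
$\Gamma^+(U)$ of norm $-1$. We set
\begin{equation}\label{eq:eps}
\eps_U=[w_1w_2w_3w_4]\,[y]^{-1}.
\end{equation}
By Lemma \ref{lem:small}(i), all elements of $\Gamma^+(U)$ of norm $-1$ have the same
class. Therefore $\eps_U$ does not depend on the choice of the $w_i$ and of $y$.
\end{construction}

\begin{lemma}\label{lem:eps}
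The class $\eps_U$ does not depend on $U$.
\end{lemma}
\begin{proof}
Let $U\neq U'$ be subspaces of dimension $5$. Assume first that $\dim(U\cap U')=4$.
We can then use the same orthogonal basis $w_1,\dots,w_4$ of $U\cap U'$ to compute
both $\eps_U$ and $\eps_{U'}$. The corresponding elements $y\in\Gamma_2(U)$ and
$y'\in\Gamma_2(U')$ have the same norm $-d$. By Lemma \ref{lem:small}(iii) we have
$[y]=[y']$, and so $\eps_U=\eps_{U'}$.

In general we use descending induction on $\dim(U\cap U')$. Choose a hyperplane $W$
of $U$ containing $U\cap U'$, and a vector $u'\in U'$ which is not in $U$. Set
$U''=W+ku'$. Then $U\cap U''=W$, hence $\eps_U=\eps_{U''}$. On the other hand,
$U''\cap U'$ is strictly larger than $U\cap U'$, hence $\eps_{U''}=\eps_{U'}$.
\end{proof}

We write $\eps$ for the common value of the classes $\eps_U$.

\begin{proposition}\label{prop:four}
The class $\eps\in\Gbar$ has the following properties.
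\begin{enumerate}
\item[(i)] For every subspace $U\subset V$ of dimension $5$, it is the class of an
element of $\Gamma^+(U)$.
\item[(ii)] For any pairwise orthogonal nonzero vectors $w_1,w_2,w_3,w_4\in V$ we have
\[
[w_1w_2w_3w_4]\in\eps\,\Gbar_2.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Assertion (i) follows from Construction \ref{constr:eps} and Lemma \ref{lem:eps}.
For (ii), apply \eqref{eq:eps} to any subspace $U$ of dimension $5$ containing
the $w_i$.
\end{proof}


\section{The Generation Theorem}

We can now prove the principal result of the paper.

\begin{theorem}\label{thm:main}
Assume that $I^4k=0$. Let $(V,q)$ be a quadratic space over $k$ such that
$\dim V\geq7$ or $q$ is an Albert form.
\begin{enumerate}
\item[(i)] For every $x\in\Gamma^+(V)$ there are a nondegenerate subspace
$U\subset V$ of dimension $5$ and an element $z\in\Gamma^+(U)$ such that $[x]=[z]$.
\item[(ii)] We have $\Spin(V)(k)=S(V)$. Consequently, $\Spin(V)(k)/R=1$.
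\end{enumerate}
\end{theorem}

We record two consequences and then give the proof.

\begin{corollary}\label{cor:four}
Under the assumptions of Theorem \ref{thm:main}, every product of an even number of
nonzero values of $q$ is a product of four values of $q$.
\end{corollary}
\begin{proof}
Such a product equals $N(x)$ for some $x\in\Gamma^+(V)$, and hence equals $N(z)$, with
$z\in\Gamma^+(U)$ as in Theorem \ref{thm:main}(i). By the Cartan--Dieudonn\'e theorem,
an element of $\SO(U)(k)$ is a product of an even number of reflections, at most five
in all. By \eqref{eq:clifford} we obtain $z=\lambda v_1v_2v_3v_4$, and then
$N(z)=q(\lambda v_1)q(v_2)q(v_3)q(v_4)$.
\end{proof}

\begin{corollary}\label{cor:BC}
Assume that $\cd_2k\leq3$. Let $G$ be a semisimple simply connected $k$-group such
that every component of its absolute Dynkin diagram is of type $B_n$ or $C_n$.
Then $G(k)/R=1$.
\end{corollary}
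\begin{proof}
The group $G$ is a product of Weil restrictions $R_{l/k}H$, where $l/k$ is finite and
separable, and $H$ is an absolutely almost simple simply connected $l$-group of type
$B_n$ or $C_n$. In the notation of \ref{subsec:R}, the ring $\mathcal{O}\otimes_kl$ is
the semilocal ring of $\Aa^1_l$ at $0$ and $1$, whence $(R_{l/k}H)(k)/R=H(l)/R$.
We have $\cd_2l\leq3$, so $I^4l=0$ by \ref{subsec:pfister}.

We now use the classification of classical groups \cite[\S26]{KMRT98}. If $H$ is of
type $C_n$, which includes the types $B_1$ and $B_2$, then $H\simeq\Sp(A,\sigma)$ and
Lemma \ref{lem:cayley} applies. If $H$ is of type $B_n$ with $n\geq3$, then $H$ is the
spinor group of a quadratic space of dimension $2n+1\geq7$, and Theorem
\ref{thm:main}(ii) applies.
\end{proof}

\begin{subsec}
\textit{Proof of Theorem \ref{thm:main}.}
We first deduce (ii) from (i). Let $x\in\Spin(V)(k)$, and let $U$ and $z$ be as in
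(i). Then $N(z)=N(x)=1$, so $z\in\Spin(U)(k)\subset S(V)$, and therefore $x\in S(V)$.
All elements of $S(V)$ are $R$-trivial by Lemma \ref{lem:cayley}.

We prove (i). By Corollary \ref{cor:isotropic} we may assume that $V$ is anisotropic,
so the results of Section \ref{sec:four} are available. Suppose that $\dim V\geq7$.
We claim that for every even $m\geq6$ we have
\begin{equation}\label{eq:shorten}
\Gbar_m\ \subset\ \Gbar_{m-2}\ \cup\ \eps\,\Gbar_{m-2}\ \cup\ \eps^2\,\Gbar_{m-2}.
\end{equation}
Recall that $\Gbar$ is abelian. Let $x\in\Gamma_m(V)$, and write
\[
x=\lambda\,(w_1\cdots w_r)(w'_1\cdots w'_s)
\]
as in Corollary \ref{cor:two-blocks}. If $r+s<m$, then $x\in\Gamma_{m-2}(V)$. So we
may assume that $r+s=m$.

If $r\geq4$, then $[w_1w_2w_3w_4]\in\eps\,\Gbar_2$ by Proposition \ref{prop:four}(ii).
There are $m-4$ other vectors in the product, hence $[x]\in\eps\,\Gbar_{m-2}$.
The same argument works if $s\geq4$.

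The only remaining possibility is $m=6$ and $r=s=3$. Since $\dim V\geq7$, there is a
nonzero vector $u\in V$ orthogonal to all six vectors $w_i$, $w'_j$. As $u^2=q(u)$ is
a nonzero scalar, we have
\[
x=\lambda\,q(u)^{-1}\,(w_1w_2w_3u)(u\,w'_1w'_2w'_3).
\]
Proposition \ref{prop:four}(ii) applies to each of the two factors in parentheses,
and it gives $[x]\in\eps^2\,\Gbar_4$. This proves \eqref{eq:shorten}.

Now let $x\in\Gamma^+(V)$ be arbitrary. Using \eqref{eq:shorten} repeatedly, we find
an integer $j\geq0$ and an element $y\in\Gamma_4(V)$ such that $[x]=\eps^j[y]$.
Let $U$ be a subspace of dimension $5$ containing the four vectors which occur in $y$.
Then $y\in\Gamma^+(U)$. By Proposition \ref{prop:four}(i), the class $\eps$ also has a
representative in $\Gamma^+(U)$. Hence so does $[x]$, as required.
\end{subsec}

\begin{subsec}
\textit{Proof of Theorem \ref{thm:main}: Albert forms.}
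Suppose that $q$ is an anisotropic Albert form. Choose a nonzero vector $e\in V$, and
set $U=e^\perp$. If $x'\in\Gamma^+(V)$ and $\rho(x')$ fixes $e$, then
$\rho(x')\in\SO(U)(k)$, so $x'\in\Gamma^+(U)$ by \eqref{eq:clifford}.

Let $x\in\Gamma^+(V)$ and $g=\rho(x)$. By what we have just said, we may assume that
the vector $f=g(e)-e$ is nonzero. We have $\tau_f(g(e))=e$. Choose a plane $P$
containing $e$ and $f$, and a nonzero vector $e'\in P$ orthogonal to $e$. Then
$\tau_{e'}\tau_fg$ fixes $e$, so
\[
x=(fe')\,x'\quad\text{with }x'\in\Gamma^+(U).
\]

Set $W=P^\perp\subset U$, and let $d$ represent the determinant of $q_W$. Since $q$
has determinant $-1$, the form $q_P$ has determinant $-d$. Thus
$q_P\simeq q(e')\qf{1,-d}$, and $N(fe')=q(f)q(e')$ is a value of $\qf{1,-d}$.
Lemma \ref{lem:two-values} gives $y\in\Gamma_2(U)$ with $N(y)=N(fe')$, and
$[y]=[fe']$ by Lemma \ref{lem:small}(iii). We obtain $[x]=[yx']$ with
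$yx'\in\Gamma^+(U)$. The proof of Theorem \ref{thm:main} is finished. \qed
\end{subsec}

\begin{remark}
If $k$ contains a square root $i$ of $-1$, then the assumption $I^4k=0$ is necessary
for Theorem \ref{thm:main} as stated. This is seen on Albert forms. Suppose that
\[
\qf{1,-a}\otimes\qf{1,-b}\otimes\qf{1,-c}\otimes\qf{1,-d}
\]
is not hyperbolic, and let $A=(a,b)\otimes(c,d)$. Rost's invariant takes the class of
$i$ in $\SK_1(A)$ to the Witt class of this form, see \cite[\S17]{KMRT98}. Hence
$\SL_1(A)(k)/R\neq1$, and $\SL_1(A)$ is the spinor group of an Albert form.
\end{remark}


\section{Weak approximation and fields of small $u$-invariant}

For a valuation $\nu$ of $k$ of rank one, we denote by $k_\nu$ the completion of $k$
at $\nu$.

\begin{proposition}\label{prop:wa}
Under the assumptions of Theorem \ref{thm:main}, let $\Sigma$ be a finite set of
pairwise inequivalent valuations of $k$ of rank one. Then $\Spin(V)(k)$ is dense in
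$\prod_{\nu\in\Sigma}\Spin(V)(k_\nu)$.
\end{proposition}
\begin{proof}
Set $G=\Spin(V)$. By Hensel's lemma the squares form an open subgroup of
$k_\nu^\times$, so every square class of $k_\nu$ contains an element of $k^\times$.
It follows that every $4$-fold Pfister form over $k_\nu$ comes from a $4$-fold Pfister
form over $k$. Thus $I^4k_\nu=0$, and Theorem \ref{thm:main}(ii) gives
$G(k_\nu)=RG(k_\nu)$.

Sawant \cite[Theorem~3]{Saw26} proved that $RG(k)$ is dense in
$\prod_{\nu\in\Sigma}RG(k_\nu)$ whenever $G$ is an absolutely almost simple simply
connected group over an infinite field $k$, and $\Sigma$ is a finite set of pairwise
independent nontrivial valuations. These conditions are satisfied here, and the
proposition follows.
\end{proof}

The inequality $\dim V\geq7$ was used only to find the vector $u$ in the last case of
the proof of \eqref{eq:shorten}. When the $u$-invariant of $k$ is at most $9$, any
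product of four vectors can be shortened, whether they are orthogonal or not. The
inequality is then unnecessary.

\begin{proposition}\label{prop:u}
Assume that every quadratic form of dimension $10$ over $k$ is isotropic. Then for
every quadratic space $V$ of dimension at least $5$ we have $\Spin(V)(k)=S(V)$ and
$\Spin(V)(k)/R=1$.
\end{proposition}
\begin{proof}
As in the proof of Theorem \ref{thm:main}, it suffices to prove assertion (i) of that
theorem for anisotropic $V$. Let $x\in\Gamma_4(V)$, and choose a subspace $U$ of
dimension $5$ with $x\in\Gamma^+(U)$. The form $q_U\otimes\qf{1,-N(x)}$ has dimension
$10$, so it is isotropic. Since $q_U$ is anisotropic, we get $q(v)=N(x)\,q(v')$ for
some nonzero $v,v'\in U$. By Lemma \ref{lem:small}(i) we have $[x]=[v\,(v')^{-1}]$.

Thus $\Gbar_4=\Gbar_2$, and by induction $\Gbar_m=\Gbar_2$ for all even $m\geq2$.
Every element of $\Gamma_2(V)$ lies in $\Gamma^+(U)$ for some subspace $U$ of
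dimension $5$, which proves the assertion.
\end{proof}


\end{document}
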